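# Small symplectic balls behave like points when b⁺ = 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anjos, Kędra and Pinsonnault proved that the space of $n$ symplectic balls in $\mathbb{CP}^2$ of total capacity less than $1$ is homotopy equivalent to a configuration space. We extend this to every closed symplectic 4-manifold with $b^+=1$, with an explicit threshold independent of $n$. We show that it fails for arbitrarily small balls in a generic K3 surface. For $\mathbb{CP}^2$ we determine how the equivalence breaks down beyond the threshold, and we compute the first Betti number of the embedding space when the total capacity is less than $3$. This gives infinitely many homotopy types for each $n\ge 9$.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic 4-manifold with canonical class $K$, and write $\omega^2=\int_M\omega\wedge\omega$. Let $B(c)=\{\pi|z|^2\le c\}\subset\mathbb C^2$. For $\delta=(\delta_1,\dots,\delta_n)$, let $\mathrm{Emb}_\delta$ be the space of symplectic embeddings $\bigsqcup B(\delta_i)\to M$. Call $\delta$ *admissible* if this space is nonempty.

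Put $\mathcal I_\delta=\mathrm{Emb}_\delta/U(2)^n$. Since $\mathrm{Symp}(B(c))\simeq U(2)$, this is weakly equivalent to the space $\Im\mathrm{Emb}(\delta,M)$ of unparametrized balls [AKP1, §2.2]. Let $\mathrm{Conf}$ be the space of $n$ ordered distinct points of $M$, and let $\mathrm{Fr}\to\mathrm{Conf}$ be the bundle of symplectic frames at these points. The *centre map* $\mathcal I_\delta\to\mathrm{Conf}$ and the 1-jet map $\mathrm{Emb}_\delta\to\mathrm{Fr}$ have the same homotopy fibres.

We regard maps as pairs via mapping cylinders. A map is *$q$-connected* if its relative homotopy vanishes in degrees $\le q$. In $\mathbb{CP}^2$, a line has area $1$.

### Previous results

- If $b^+=1$, then $\mathrm{Emb}_\delta$ is connected (McDuff [Mc], Li–Liu [LL]).
- For one small ball in a rational surface with $\chi\le 11$, one has $\mathcal I_\delta\simeq M$ (Lalonde–Pinsonnault [LP], Pinsonnault [P1], Anjos–Li–Li–Pinsonnault [ALLP]).
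- For $n\le4$ balls in $\mathbb{CP}^2$, all the homotopy types are known [P1, AKP1].
- For any number of balls in $\mathbb{CP}^2$, the centre map is an equivalence if $\sum\delta_i<1$. This is the main theorem of Anjos–Kędra–Pinsonnault [AKP2].

Question 1 of [AKP2] asks whether small balls always behave like points. Question 2 asks whether one manifold can have infinitely many homotopy types of embedding spaces. That paper shows that restriction across a single wall, such as $\sum\delta_i=1$, is not an equivalence. For nine balls it finds infinitely many walls given by $(-2)$-classes, and conjectures that the spaces on their two sides are not homotopy equivalent.

### New results

Define
$$\varepsilon(M,\omega)=\min\Big\{\sqrt{\omega^2},\ \inf\frac{\omega(A)}m\Big\},$$
where the infimum is over $A\in H_2(M;\mathbb Z)$ and integers $m\ge1$ with $\omega(A)>0$ and $m(m-1)\le A^2+K\cdot A+2$.

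**Theorem 1.** *If $b^+(M)=1$, then $\varepsilon(M,\omega)>0$. For every $n$, the centre map is a weak homotopy equivalence whenever $\sum\delta_i<\varepsilon(M,\omega)$.*

For a class of degree $d$ in $\mathbb{CP}^2$, the condition on $m$ reads $m(m-1)\le(d-1)(d-2)$. Hence $\varepsilon=1$, and we recover the main theorem of [AKP2]. Theorem 1 also covers all rational and ruled surfaces, Enriques and Dolgachev surfaces, and non-Kähler manifolds with $b^+=1$.

**Theorem 2.** *Let $\delta$ be admissible for $\mathbb{CP}^2$, with $\sum\delta_i\ge1$. Let $k$ be the least number of capacities whose sum is at least $1$. The centre map is not $(2k-4)$-connected. It is $(2k-5)$-connected, except possibly when $k=4$ and $\sum\delta_i\ge3$.*

Thus the centre map is an equivalence exactly when $\sum\delta_i<1$. Nevertheless, $n\ge16$ equal balls have the homotopy groups of $\mathrm{Conf}$ in degrees $\le2\sqrt n-6$, even if they fill almost all the volume.

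**Theorem 3.** *Let $\delta$ be admissible for $\mathbb{CP}^2$, with $\sum\delta_i<3$ (this is automatic for $n\le9$). Then $b_1(\mathrm{Emb}_\delta)$ is the cardinality of the finite set*
$$R(\delta)=\Big\{(d;m)\in\mathbb Z_{>0}\times\mathbb Z_{\ge0}^n:\ \sum m_i=3d,\ \ \sum m_i^2=d^2+2,\ \ \sum m_i\delta_i\ge d\Big\}.$$
*For each $n\ge9$, both $\mathrm{Emb}_\delta$ and $\mathcal I_\delta$ take infinitely many homotopy types.*

This answers Question 2. It also proves the conjecture above, because $b_1$ strictly increases when the capacities increase across a $(-2)$-wall.

**Theorem 4.** *Let $\omega$ be a Kähler form on a K3 surface with $\omega(A)\ne0$ for every nonzero integral class $A$. For one ball of any capacity $0<\delta<\sqrt{\omega^2}$, the space $H_3(\mathrm{Emb}_\delta;\mathbb Q)$ is infinite-dimensional. Hence $\mathcal I_\delta$ is not weakly equivalent to a finite complex.*

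So the answer to Question 1 is yes for $b^+=1$ and no in general. The main tool is a Nakai–Moishezon theorem.

**Theorem 5.** *Let $J$ be an almost complex structure tamed by a symplectic form $\sigma$ on a closed 4-manifold $X$ with $b^+=1$. A class $a\in H^2(X;\mathbb R)$ contains a form taming $J$ if and only if $a^2>0$, $a\cdot[\sigma]>0$, and $a\cdot\Gamma>0$ for every irreducible $J$-curve $\Gamma$.*

Zhang asked for such a theorem [Z, Question 1.4]. He proved it for generic $J$, and for almost Kähler $J$ on blow-ups of $\mathbb{CP}^2$ at up to nine points and on some ruled surfaces. The recent preprint [O] proves that tamed structures are almost Kähler and describes the compatible cone in terms of the tame cone. We do not use it.

### Standard inputs

We use positivity of intersections, adjunction, Gromov compactness, and transversality for simple curves in generic families [MS]. We also use this consequence of wall crossing and Taubes's theorem ([LL, Lemmas 2.3 and 3.3, §2.3]; see [Z, §2.1] for tame $J$).

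**(SW)** If $b^+(X)=1$, $J$ is tamed, and an integral class $D$ satisfies $D^2-K\cdot D\ge2b_1(X)$, then $D$ or $K-D$ is *effective*: it is a possibly empty sum of classes of irreducible $J$-curves.

Other cited results are stated where they are used. The letter $C$ denotes constants.

## 2. Proof of Theorem 5

We use Sullivan's duality between taming forms and positive currents [Su], and split off the curves in a current as in Siu's decomposition.

Fix a $J$-Hermitian metric. Let $\mathcal P\to X$ be the bundle of complex lines, viewed as unit bivectors $\xi=v\wedge Jv$. A *positive current* is a functional $T(\beta)=\int_{\mathcal P}\beta(\xi)\,d\mu$ on 2-forms, where $\mu$ is a finite positive measure. We also write $\mu$ for its image on $X$. For a Borel set $Y\subset X$, restricting $\mu$ defines $1_YT$.

In the next three lemmas, $T$ is positive and closed, and $\Gamma$ is an irreducible $J$-curve.

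**Lemma 2.1.** *A ball of radius $r$ has $\mu$-measure at most $Cr^2$.*

*Proof.* Take coordinates $z$ at the centre with $J(0)=i$. Let $\omega_0$ be the standard form and $\vartheta$ its radial primitive, so $|\vartheta|=|z|/2$. Near $0$, the Euclidean norm of $\xi$ is at most $(1+C|z|)\,\omega_0(\xi)$.

Let $\chi$ be nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $m(r)=T(\chi(|z|/r)\omega_0)$. The identity $T(d(\chi(|z|/r)\vartheta))=0$ gives
$$m(r)\le(1+Cr)\,\tfrac r2\,m'(r).$$
Hence $e^{2Cr}r^{-2}m(r)$ is nondecreasing for small $r$. The constants are uniform in the centre. ∎

The next lemma is of Skoda–El Mir type; compare [E].

**Lemma 2.2.** *$1_\Gamma T=\lambda[\Gamma]$ for some $\lambda\ge0$.*

*Proof.* Near an embedded point of $\Gamma$, take coordinates $(z,w)$ with $\Gamma=\{w=0\}$, with $J=i$ along $\Gamma$, and with $|w|<1/e$. Write $w=e^{u+i\theta}$ and $\zeta=dw/w$. Then $\zeta\circ J-i\zeta$ is bounded. With $N^2=|\zeta(v)|^2+|\zeta(Jv)|^2$, we get
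$$(du\wedge d\theta)(\xi)=\tfrac12N^2-\tfrac12|\zeta(Jv)-i\zeta(v)|^2\ge\tfrac12N^2-C.$$

Let $f\geq 0$ be a cutoff function supported in the chart. Let $\eta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The functions $g_l(u)=\eta(u+l)/|u|$ satisfy
$$g_l^2\le\eta(u+l)/u^2\le g_l'\le C.$$
The form $f^2g_l\,d\theta$ is smooth, so $T(d(f^2g_l\,d\theta))=0$. Therefore
$$\int f^2g_l'N^2\,d\mu\le C+C\int fg_lN\,d\mu\le C+C\Big(\int f^2g_l'N^2\,d\mu\Big)^{1/2}.$$
The left side is thus bounded in $l$. Hence $fN/|u|$ is square integrable over the complement of $\Gamma$.

The smooth functions $\chi_l=\eta(\log|u|-l)$ converge pointwise to $1_\Gamma$. The restriction of $d\chi_l$ to $\xi$ is bounded by $CN/|u|$ and is supported in $e^l\le|u|\le e^{l+1}$. For a 1-form $\alpha$ supported where $f=1$, dominated convergence gives
$$(1_\Gamma T)(d\alpha)=\lim T(\chi_l\,d\alpha)=-\lim T(d\chi_l\wedge\alpha)=0.$$

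So, away from the finitely many singular points, $1_\Gamma T$ is a closed current of order zero supported on a connected surface. By Federer's support theorem [D, III.2.C], it equals $\lambda[\Gamma]$ there. Points have no mass by Lemma 2.1, so equality holds on $X$. Positivity gives $\lambda\ge0$. ∎

**Lemma 2.3.** *If $\mu(\Gamma)=0$, then $[T]\cdot[\Gamma]\ge0$.*

*Proof.* Identify a neighbourhood of the diagonal in $X\times X$ with a neighbourhood of the zero section of $TX$ by $v=\exp_x^{-1}y$. Take the Mathai–Quillen Thom form [MQ] for the Levi-Civita connection, transported to the unit disc bundle by a radial diffeomorphism. It is the sum of $h(|v|)\,Dv^1\wedge\dots\wedge Dv^4$, with $h\ge0$, and of terms containing two or no factors $Dv^i$.

Rescaling gives a closed form
$$\Theta_r=r^{-4}h(|v|/r)\,Dv^1\wedge\dots\wedge Dv^4+O(r^{-2}).$$
It is dual to the diagonal and supported where $\operatorname{dist}(x,y)\le r$.

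Let a prime denote parallel transport from $y$ to $x$. On the support of $\Theta_r$, the Jacobi equation gives $Dv(V,W)=W'-V+O(r^2)(|V|+|W|)$. So, on complex lines $\xi_1$ at $x$ and $\xi_2$ at $y$, the form $Dv^1\wedge\dots\wedge Dv^4$ takes the value $\xi_1\wedge\xi_2'+O(r^2)$.

The self-dual and anti-self-dual parts of a unit simple bivector both have norm $1/\sqrt2$. Hence
$$\xi_1\wedge\xi_2'=\tfrac12|\xi_1^--(\xi_2')^-|^2-\tfrac12|\xi_1^+-(\xi_2')^+|^2.$$
The self-dual part of a complex line is half the fundamental form of the metric, so $|\xi_1^+-(\xi_2')^+|=O(r)$. We conclude that $\Theta_r(\xi_1,\xi_2)\ge-Cr^{-2}$.

By Lemma 2.1 applied to $[\Gamma]$, the area of $\Gamma$ in any $r$-ball is at most $Cr^2$. Thus
$$[T]\cdot[\Gamma]=(T\otimes[\Gamma])(\Theta_r)\ge-C\,\mu\{x:\operatorname{dist}(x,\Gamma)\le r\}.$$
The right side tends to $-C\mu(\Gamma)=0$. ∎

*Proof of Theorem 5.* The conditions are necessary, since taming forms are positive on curves and form a convex set.

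Suppose that they hold but that $a$ contains no taming form. In $C^0(\mathcal P)$, the affine space of closed forms in class $a$ then misses the open cone of positive functions. Hahn–Banach gives a nonzero closed positive current $T$ with $a\cdot[T]\le0$.

Distinct irreducible curves meet in finite sets, which have no mass. So only countably many curves $\Gamma_j$ have positive mass, and Lemma 2.2 gives
$$T=T_0+\sum\lambda_j[\Gamma_j],\qquad\lambda_j>0.$$
The series converges in mass. The current $T_0$ is closed and positive, and has no mass on any curve. By Lemma 2.3, $[T_0]$ is nonnegative on effective classes.

Let $e$ be an integral class in the forward cone $\{e^2>0,\ e\cdot[\sigma]>0\}$. For large $l$, the class $K-le$ has negative area, so $le$ is effective by (SW). Thus $[T_0]$ is nonnegative on the forward cone. Since $a$ lies in this open cone, $a\cdot[T_0]>0$ unless $[T_0]=0$. In the latter case $T_0(\sigma)=0$, so $T_0=0$.

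Since also $a\cdot\Gamma_j>0$ and $T\neq0$, we get $a\cdot[T]>0$. This is a contradiction. ∎

## 3. From taming classes to families of balls

A *datum* $x=(\varphi,J)$ consists of an $\omega$-tame $J$ and germs $\varphi_i:(\mathbb C^2,0)\to(M,p_i)$ of $J$-holomorphic symplectic embeddings, at distinct points $p_i$. Let $X_x$ be the complex blow-up at these points, with exceptional spheres $\Sigma_i$ in classes $E_i$.

- The datum is *good* if the class $a=a_\delta=[\omega]-\sum\delta_iE_i$ contains a form taming the almost complex structure of $X_x$.
- It is *carried* by $\psi\in\mathrm{Emb}_\delta$ if $\psi$ has germ $\varphi$ and extends to a $J$-holomorphic symplectic embedding of slightly larger balls.

Families are smooth, are parametrized by compact manifolds, and have charts of uniform size.

Put $\tau=\pi|z|^2$, and normalize $d^c$ by $d^c\tau=\vartheta$. If $H>0$ and $H'>0$, the form $d(H(\tau)\vartheta/\tau)$ is Kähler on $\mathbb C^2\setminus0$. If $H=\rho+\tau$ near $0$, it extends to a Kähler form on the blow-up with exceptional area $\rho$. Taking $H=\tau$ near the edge of the charts shows two things. Every $X_x$ is tamed in the class $a_\rho$ for small $\rho$, and carried data are good.

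The next result is a parametric form of the McDuff–Polterovich blow-down [MP]. It holds for any $b^+$.

**Proposition 3.1.** *Let $x_t=(\varphi_t,J_t)$, $t\in P$, be a family of good data. There is a family $\psi_t\in\mathrm{Emb}_\delta$ and a homotopy through good data, fixing $\varphi_t$, from $x_t$ to data carried by $\psi_t$. If $x_t$ is carried by $\psi_t^0$ near $\partial P$, we can take $\psi_t=\psi_t^0$ on $\partial P$.*

*Proof.* For small $\lambda>0$, let $W_\lambda(x)$ be the set of 1-forms $\alpha$ on $M$ such that $\omega+d\alpha$ tames $J$ and
$$\varphi_i^*\alpha=(\lambda^{-2}-1)\vartheta\quad\text{near }B(\lambda^2\delta_i).$$
This set is convex.

*Step 1: if $x$ is good, then $W_\lambda(x)\neq\emptyset$ for all small $\lambda$.* Taming is an open condition. So we can choose $\delta_i<\delta_i''<\delta_i'$ and a taming form $\sigma$ in class $a_{\delta'}$. We work near one exceptional sphere $\Sigma$ and drop the index.

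Let $\mathrm{pr}$ be the projection from the blown-up chart to $\Sigma$. The form $\sigma_1=\mathrm{pr}^*(\sigma|_\Sigma)+\omega_0$ is Kähler. Off $\Sigma$ it equals $dd^cF$, where
$$F=\delta'\log\tau+u\circ\mathrm{pr}+\tau$$
for some smooth function $u$ on $\Sigma$.

By the relative Poincaré lemma, $\sigma-\sigma_1=d\gamma$ with $|\gamma|\le C|z|$ in a smooth metric on the blow-up. Choose a cutoff $\chi(|z|)$, equal to $1$ near $\Sigma$, with $\sup|z||d\chi|$ small. Then
$$\sigma-d(\chi\gamma)=(1-\chi)\sigma+\chi\sigma_1-d\chi\wedge\gamma$$
is still taming. So we may assume that $\sigma=\sigma_1$ on $\{|z|\le r_0\}$.

Choose $H$ with $H'>0$, $H<\delta''$, and $H(\tau)=\tau$ near $[0,\delta]$. Put
$$\Phi_\lambda=\int_0^{\tau/\lambda^2}H(s)\,\frac{ds}s+\delta''\log\lambda^2.$$
This function is smooth and strictly plurisubharmonic, and $dd^c\Phi_\lambda=\lambda^{-2}\omega_0$ near $B(\lambda^2\delta)$. It satisfies
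$$\delta''\log\lambda^2\le\Phi_\lambda\le\delta''\log(\lambda^2+\tau)+C.$$
Fix a constant $b$ such that $\Phi_\lambda-b<F-1$ near $|z|=r_0$ for all $\lambda\le1$. On $B(2\lambda^2\delta)$ we have $F\le\delta'\log\lambda^2+C$. Since $\delta'>\delta''$, it follows that $\Phi_\lambda-b>F+1$ there when $\lambda$ is small.

On $\{|z|\le r_0\}$, replace $\sigma$ by $dd^c$ of a regularized maximum [D, I.5.18] of $F$ and $\Phi_\lambda-b$. We obtain a smooth closed form on $M$ that tames $J$ and equals $\lambda^{-2}\omega_0$ near each $B(\lambda^2\delta_i)$. Outside fixed small charts it equals $\sigma$, so its class is $[\omega]$. Write it as $\omega+d\alpha_\lambda$. After adding an exact form, $\alpha_\lambda\in W_\lambda(x)$.

*Step 2: a smooth choice.* For $t$ near $t_0$, choose Hamiltonian diffeomorphisms $h_t$, smooth in $t$, with $h_{t_0}=\mathrm{id}$ and $h_t\varphi_{t_0}=\varphi_t$ on those fixed charts. Outside the charts, $\omega+d\alpha_\lambda$ is independent of $\lambda$. Hence $(h_t)_*\alpha_\lambda\in W_\lambda(x_t)$ on a neighbourhood of $t_0$ that is independent of $\lambda$.

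Near $\partial P$, use instead the form $(\psi_t^0)_*\big((H_\lambda(\tau)/\tau-1)\vartheta\big)$, extended by zero. Here $H_\lambda'>0$, $H_\lambda=\lambda^{-2}\tau$ near $[0,\lambda^2\delta_i]$, and $H_\lambda=\tau$ near the edge of the enlarged ball.

By compactness and a partition of unity on $P$, we obtain a single $\lambda$ and a smooth family $\alpha_t\in W_\lambda(x_t)$ that equals this radial choice on $\partial P$.

*Step 3: Moser's argument.* Drop $t$. Let $g_s$ be the Moser flow determined by $\alpha$, so that $g_s^*(\omega+s\,d\alpha)=\omega$. In the chart $\varphi_i$, on $B(\lambda^2\delta_i)$, it is multiplication by $(1-s+s\lambda^{-2})^{-1/2}$. Therefore
$$\psi_i(z)=g_1^{-1}\varphi_i(\lambda z)$$
defines an element of $\mathrm{Emb}_\delta$ with germ $\varphi$.

The pairs $(\varphi,g_s^*J)$ are data. They are good, because $g_s$ lifts to an isomorphism of blow-ups preserving $a$. The last one is carried by $\psi$.

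On $\partial P$, the flow is radial in the charts $\psi^0$. So $(\psi^0)^{-1}\psi$ is radial and symplectic, hence the identity. ∎

**Choosing data.** Suppose we are given a map $(P,\partial P)\to(\mathrm{Fr},\mathrm{Emb}_\delta)$. After a homotopy it is smooth and constant along a collar. It then comes from a family of data that is carried by the given embeddings near $\partial P$.

Indeed, the parametric Darboux theorem gives germs with the prescribed frames. Two families of germs with the same frames are joined by the rescaling $h(sz)/s$ of their transition maps $h$. Finally, $J_t$ is a section of a bundle with contractible fibres, so it can be extended from the charts.

A *generic* family is obtained by perturbing $J_t$ outside small charts, and for $t$ outside a collar. Every irreducible curve other than the $\Sigma_i$ leaves these charts, so the usual transversality theorem applies. Simple curves of genus $g$ in class $A$ form a manifold of dimension
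$$\dim P+2(g-1-K\cdot A)\le\dim P-c(A),\qquad c(A):=K\cdot A-A^2.\tag{1}$$
Here $K$ is the canonical class of the blow-up, and the inequality is adjunction. The number $c(A)$ is even. Distinct simple curves impose independent conditions on the parameter.

**Remark 3.2.** A family of cohomologous Kähler structures on $M$ over a disc, with Kähler form $\omega$ at the centre and with $n$ marked points, gives a family of data with the same pointed complex surfaces. To see this, make the Kähler forms flat near the points by cutting off the terms of order at least three in local potentials. Then apply Moser's theorem.

Call a class $A=A_0-\sum m_iE_i$, with $A_0\in H_2(M;\mathbb Z)$, *obstructing* if
$$m_i\ge0,\qquad0<\omega(A_0)\le\sum m_i\delta_i,\qquad\sum m_i(m_i-1)\le A_0^2+K\cdot A_0+2.$$
The last condition says that $A^2+K\cdot A\ge-2$. By positivity of intersections and adjunction, every irreducible curve $\Gamma\subset X_x$ with $a\cdot\Gamma\le0$ has an obstructing class.

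**Proposition 3.3.** *Suppose $b^+(M)=1$ and $\sum\delta_i^2<\omega^2$. If $q\geq 0$ and $c(A)>q$ for every obstructing class, then $\delta$ is admissible and the centre map is $q$-connected.*

*Proof.* Take a map $(D^j,\partial D^j)\to(\mathrm{Fr},\mathrm{Emb}_\delta)$ with $0\le j\le q$, and choose generic data for it. By (1), no irreducible curve has an obstructing class. We also have $a^2>0$, and $a\cdot a_\rho>0$ for small $\rho$. By Theorem 5, all the data are good. Proposition 3.1 now lifts the disc to $\mathrm{Emb}_\delta$, relative to its boundary. ∎

*Proof of Theorem 1.* Let $(A,m)$ be as in the definition of $\varepsilon$. Write $A=s[\omega]+A'$ and $K=s_0[\omega]+K'$, with $A',K'\in[\omega]^\perp$. The intersection form is negative definite on $[\omega]^\perp$. Write it there as $-|\cdot|^2$. Then
$$m(m-1)+|A'+K'/2|^2\le(s^2+s_0s)\,\omega^2+|K'|^2/4+2.$$
So only finitely many such classes have $\omega(A)\le1$, and $\omega(A)$ is bounded below by a positive constant. The same inequality gives $m\le C(1+\omega(A))$. Hence $\varepsilon>0$.

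Now let $\sum\delta_i<\varepsilon$. Then $\sum\delta_i^2<\omega^2$. An obstructing class would have $m=\max m_i\ge1$ and $\omega(A_0)\le m\sum\delta_i<m\varepsilon$, contrary to the definition of $\varepsilon$. So Proposition 3.3 applies for every $q$. ∎

**Counting spheres.** We will detect relative classes by parametrized curve counts, in the spirit of Kronheimer [Kr] and Smirnov [Sm]. Let $\delta$ be admissible, let $a\cdot A\le0$, and suppose that $q=2+2K\cdot A$ is $2$ or $4$. Assume:

$(*)$ In generic families of dimension $\le q+1$, every genus-zero stable map in class $A$ is a simple sphere.

Since $H_0(\mathrm{Fr},\mathrm{Emb}_\delta)=0$, relative homology equals relative oriented bordism in degree $q$. Given a bordism class, choose generic data for it and count the $A$-spheres with signs. There are none over good data, and so none near the boundary. By $(*)$, the count is finite and invariant under bordism. This defines
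$$\ell_A:H_q(\mathrm{Fr},\mathrm{Emb}_\delta)\to\mathbb Z.$$
By Proposition 3.1, a family of data over $D^q$ that is good on the boundary defines a relative class. On that class, $\ell_A$ is the count for the given family.

## 4. Proof of Theorem 2

In this section and the next, $M=\mathbb{CP}^2$ and $L$ is the class of a line. Let $\delta$ be admissible, so that $\sum\delta_i^2<1$. An obstructing class $A=dL-\sum m_iE_i$ satisfies
$$m_i\le d,\qquad\sum m_i^2>d^2,\tag{2}$$
by adjunction and Cauchy–Schwarz respectively.

**Lemma 4.1.** *Every obstructing class has $c(A)\ge2$. If $\sum\delta_i<3$, then also $A^2+K\cdot A=-2$. In that case $c(A)=2+2K\cdot A$ and $K\cdot A\ge0$.*

*Proof.* Fix a carried datum. Let $D$ be an integral class with $D^2\ge K\cdot D$ and $D\cdot L\ge-2$. Then $K-D$ has negative degree, so it is not effective. By (SW), $D$ is effective. Thus $D=0$ or $a\cdot D>0$.

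Taking $D=A$ rules out $c(A)\le0$. If $A^2+K\cdot A\ge0$, we can take $D=A+K$ and get $a\cdot A\ge-a\cdot K=3-\sum\delta_i$. This is impossible when $\sum\delta_i<3$. ∎

Choose a set $I$ of $k$ indices with $\sum_I\delta_i\ge1$. The class $L-\sum_IE_i$ is obstructing and has $c=2k-4$. In particular, $k\ge3$.

**Connectivity.** By Proposition 3.3, it suffices to prove $c(A)\ge2k-4$ for every obstructing class. Put $r=k-1$ and order the capacities decreasingly. Since $\delta_1+\dots+\delta_r<1$,
$$d\le\sum m_i\delta_i\le d\sum_{i\le r}(\delta_i-\delta_r)+\delta_r\sum m_i<d+\delta_r\Big(\sum m_i-rd\Big).$$
So $\sum m_i\ge rd+1$.

The case $k=3$ follows from Lemma 4.1. So does the case $k=4$ with $\sum\delta_i<3$, because then $K\cdot A=\sum m_i-3d\ge1$.

Let $r\ge4$. We have $c(A)=(\sum m_i^2-d^2)+(\sum m_i-3d)$. If $d\le2r-4$, use $m_i^2\ge m_i$ to get
$$c(A)\ge2(rd+1)-d^2-3d=2r-2+(d-1)(2r-4-d)\ge2r-2.$$
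If $d\ge2r-3$, use (2) to get $c(A)\ge(r-3)d+2\ge2r-1$. In both cases $c(A)\ge2k-4$.

**Sharpness.** The space $\mathcal J$ of tame structures is contractible. By Gromov's theorem, two distinct points lie on a unique $J$-line, which depends smoothly on $J$ and on the points. So
$$Z_I=\{(J,p):\text{the points }p_i,\ i\in I,\text{ lie on a }J\text{-line}\}$$
is a closed cooriented submanifold of $\mathcal J\times\mathrm{Conf}$ of codimension $2k-4$. Good data avoid it.

Given a map $(P,\partial P)\to(\mathrm{Conf},\mathcal I_\delta)$ from a compact oriented $(2k-4)$-manifold, choose structures $J_t$ that are standard near the balls over $\partial P$. The intersection number with $Z_I$ is then a homotopy invariant. It always vanishes if the centre map is $(2k-4)$-connected. We find a map for which it is nonzero.

For $k\ge5$, take a small disc in $\mathrm{Conf}$ that meets the standard collinearity locus once, transversally. Turn it into a family of data by Remark 3.2, and perturb so that the family over the boundary is generic. The boundary has dimension $2k-5$, so its data are good by (1), the bound just proved, and Theorem 5. Proposition 3.1 gives a relative class with intersection number $\pm1$.

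For $k\le4$, let $h_i$ be the hyperplane class of the $i$th factor of $(\mathbb{CP}^2)^n$, and $h$ that of the dual plane. The collinearity class is the push-forward of $\prod_I(h_i+h)$. It is therefore the elementary symmetric polynomial $e_{k-2}(h_i:i\in I)$.

Restriction from $(\mathbb{CP}^2)^n$ to $\mathrm{Conf}$ is injective on $H^2$. By duality, its kernel on $H^4$ is spanned by the diagonal classes $h_i^2+h_ih_j+h_j^2$. Comparing coefficients shows that $e_2$ is not in their rational span. So $e_{k-2}\ne0$ in $H^*(\mathrm{Conf};\mathbb Q)$, and it pairs nontrivially with some closed oriented manifold $P\to\mathrm{Conf}$. ∎

## 5. Proof of Theorem 3

Identify $(d;m)$ with $dL-\sum m_iE_i$. Then $R=R(\delta)$ is the set of obstructing classes with $K\cdot A=0$ and $A^2=-2$. It is finite, since $d^2\le(d^2+2)\sum\delta_i^2$ bounds $d$.

The space $\mathrm{Conf}$ is simply connected. The first Chern classes $3h_i$ of the tangent spaces at the $n$ points form a basis of $H^2(\mathrm{Conf};\mathbb Q)$. So $\pi_1(\mathrm{Fr})$ is finite and $\pi_2(\mathrm{Fr})=0$. It follows that
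$$H_1(\mathrm{Emb}_\delta;\mathbb Q)\cong H_2(\mathrm{Fr},\mathrm{Emb}_\delta;\mathbb Q).\tag{3}$$
If $n\le2$, then $\sum\delta_i<1$, $R$ is empty, and Theorem 1 gives the formula. Assume from now on that $n\ge3$.

### Step 1: generic families of dimension at most three

By Lemma 4.1, adjunction and (1), the only irreducible curves with $a\cdot\Gamma\le0$ in such a family are embedded spheres with class in $R$.

Every simple sphere has $K\cdot\Gamma\le0$, by (1). For each parameter, at most one has $K\cdot\Gamma=0$, since each imposes two conditions. So a genus-zero stable map in a class $A\in R$ covers a single simple sphere. As $A$ is primitive, $(*)$ holds.

The normal Cauchy–Riemann operator of an embedded $(-2)$-sphere is injective, with two-dimensional cokernel. Consequently, the parameters that are not good form disjoint compact submanifolds $Z_A$, $A\in R$, of codimension two. An *$A$-meridian* is a small 2-disc family that meets $Z_A$ transversally at its centre and is good elsewhere.

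### Step 2: the lower bound

We realize each $A=(d;m)\in R$ by the classical construction with points on a cubic. Let $Q$ be a smooth plane cubic, with a flex as origin. The group $\mathbb Z^n/\mathbb Zm$ has cyclic torsion, so it embeds in $Q$. Let $p_i\in Q$ be the images of the basis vectors. They are distinct.

Blow up these points, and write $Q$ also for the proper transform, which is anticanonical. By construction, a class orthogonal to $K$ restricts to the trivial line bundle on $Q$ exactly when it lies in $\mathbb ZA$.

Consider the sequence
$$0\to\mathcal O(A+K)\to\mathcal O(A)\to\mathcal O_Q\to0.$$
Since $H^2(A+K)=H^0(-A)^*=0$, it gives $h^1(A)\ge1$. Also $\chi(A)=0$ and $h^2(A)=0$. Hence $A$ is effective.

Some component $\Gamma$ of a divisor in class $A$ has $a\cdot\Gamma\le0$. It is not $Q$, because $a\cdot Q=3-\sum\delta_i>0$. By Lemma 4.1, $\Gamma$ is a smooth rational curve with $\Gamma\cdot Q\le0$. So it is disjoint from $Q$, and its class lies in $\mathbb ZA$. It has square $-2$ and positive degree, so its class is $A$.

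By Remark 3.2, this gives a datum with an $A$-sphere. Put it in a two-parameter family in which that sphere is cut out transversally. Perturb generically and shrink the disc. The result is an $A$-meridian.

On this meridian, $\ell_A=\pm1$ and $\ell_{A'}=0$ for the other $A'\in R$. By (3), $b_1(\mathrm{Emb}_\delta)\ge|R|$.

### Step 3: the upper bound

Fix the smooth $n$-fold blow-up $X$, and let $G$ be its group of homologically trivial diffeomorphisms. Let $\mathcal A_\delta$ be the space of almost complex structures with canonical class $K$ that are tamed in class $a_\delta$ and have an embedded holomorphic sphere in each class $E_i$. Put $Y_\delta=\mathcal A_\delta\times_GEG$. Choose $0<\rho<\min(1/n,\delta_1,\dots,\delta_n)$, and write $\rho$ also for $(\rho,\dots,\rho)$.

We use three known facts.

1. The group $G$ acts transitively on the symplectic forms with a given class and canonical class $K$ [Mc]. The space $Y_\delta$ classifies the group of symplectomorphisms of the blow-up preserving each exceptional sphere. Blowing down identifies this group, up to homotopy, with the stabilizer of the balls in $\mathrm{Symp}(\mathbb{CP}^2)\simeq PU(3)$. So blowing up gives a homotopy fibration $PU(3)\to\mathcal I_\delta\to Y_\delta$. See [LP, §2] and [AKP2, (1.1)–(1.2)].
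2. Every structure with canonical class $K$ that is tamed in class $a_\rho$ has embedded spheres in all the classes $E_i$ ([P2, Lemma 1.2], [AKP2, Lemma 6.1]).
3. In a rational symplectic 4-manifold, two homologous embedded symplectic $(-2)$-spheres are related by a homologically trivial symplectomorphism. This is due to Borman–Li–Wu [BLW]; see [LLW, §1.3] for this formulation.

By Theorem 5, $\mathcal A_\delta$ is the open subset of $\mathcal A_\rho$ on which no irreducible curve has $a_\delta\cdot\Gamma\le0$. Step 1 applies verbatim to generic families in $\mathcal A_\rho$. So $H_j(\mathcal A_\rho,\mathcal A_\delta)=0$ for $j\le1$, and $H_2(\mathcal A_\rho,\mathcal A_\delta)$ is generated by meridians.

Any two $A$-meridians are homologous up to sign and the action of $G$. To see this, use facts 1 and 3 to arrange that their centres are tamed by the same form and have the same $A$-sphere. The tame structures that make this sphere holomorphic form a connected space, which lies in $\mathcal A_\rho$ by fact 2. Join the centres by a path in this space.

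Thicken the path to a family over $D^2\times[0,1]$ in which the sphere is cut out transversally. We can make its ends the two meridians, after shrinking them and possibly reversing one orientation. After a generic perturbation fixing the ends, the path persists as a component of $Z_A$. A thin tube around it gives the required homology.

The Serre spectral sequence over $BG$ now gives
$$\dim H^2(Y_\rho,Y_\delta;\mathbb Q)\le|R|.\tag{4}$$

Use rational coefficients for the rest of this step. By fact 1, $H^j(Y_\delta)\cong H^j(\mathcal I_\delta)$ for $j\le2$, and likewise for $\rho$.

Let $\nu_i\in H^2(Y_\rho)$ be the fibre integral, over the $i$th exceptional sphere, of the square of its normal Euler class. Over $\mathcal I_\delta$ or $\mathcal I_\rho$, this sphere is $\mathbb P(T_{p_i}\mathbb{CP}^2)$, with normal bundle $\mathcal O(-1)$. So $\nu_i$ pulls back to $-c_1(T_{p_i}\mathbb{CP}^2)$. By Theorem 1, $H^1(Y_\rho)=0$ and the $\nu_i$ form a basis of $H^2(Y_\rho)$.

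The $U(2)^n$-bundle $\mathrm{Emb}_\delta\to\mathcal I_\delta$ has first Chern classes $-\nu_i$. Its low-degree exact sequence, followed by the exact sequence of the pair $(Y_\rho,Y_\delta)$, gives
$$b_1(\mathrm{Emb}_\delta)=b_1(Y_\delta)+\dim\ker\big(H^2(Y_\rho)\to H^2(Y_\delta)\big)=\dim H^2(Y_\rho,Y_\delta).$$
With (4) and Step 2, this proves $b_1(\mathrm{Emb}_\delta)=|R|$. It also gives $|R|-n\le b_1(\mathcal I_\delta)\le|R|$.

### Step 4: $|R|$ is unbounded

For small $t>0$, put $s=\frac13-2t^2$ and $\delta=(s-t,\,s+t,\,s,\dots,s)\in\mathbb R^9$. Then
$$\sum\delta_i=3-18t^2,\qquad\sum\delta_i^2=1-10t^2+36t^4<1.$$

We check admissibility using Proposition 3.3 with $q=0$. An obstructing class has $A^2\le-1$, by Cauchy–Schwarz. If also $c(A)\le0$, adjunction forces $A^2=K\cdot A=-1$. Then $\sum m_i=3d-1$ and $\sum(m_i-d/3)^2=1+2d/3$. Hence
$$(m_1-m_2)^2\le2+4d/3\le2(3d-1).$$
With $y=t\sqrt{3d-1}$, we get
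$$a\cdot A=\tfrac13+2y^2+t(m_1-m_2)\ge\tfrac13+2y^2-\sqrt2\,y>0.$$
This is a contradiction, so $\delta$ is admissible.

The class $(3j;\,j-1,\,j+1,\,j,\dots,j)$ has area $18jt^2-2t$. It therefore lies in $R(\delta)$ for $1\le j\le1/(9t)$. For $n>9$, add $n-9$ tiny balls, keeping the total capacity below $3$.

As $t\to0$, the first Betti numbers of $\mathrm{Emb}_\delta$ and $\mathcal I_\delta$ stay finite and tend to infinity. ∎

## 6. Proof of Theorem 4

Let $\kappa=[\omega]$, and let $S$ be the set of integral classes $A$ with $A^2=-2$ and $0<\kappa\cdot A\le\delta$.

This set is infinite. The K3 lattice contains a $(-2)$-class $A_1$ orthogonal to a totally isotropic sublattice $\Lambda$ of rank two. Every class in $A_1+\Lambda$ has square $-2$, and $\kappa(\Lambda)$ is dense in $\mathbb R$.

**The invariants.** For $A\in S$, the class $A-E$ has $a\cdot(A-E)\le0$ and $q=4$. We check $(*)$.

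A simple sphere $\Gamma\ne\Sigma$ with $\Gamma\cdot E=m\ge0$ imposes $2+2m$ conditions. A stable map in class $A-E$ has a component covering such a sphere with $m\ge1$. In a generic family of dimension at most five, we must have $m=1$, and the only other possible simple component is $\Sigma$. So $A-E=l[\Gamma]+l'E$. Since $A$ is primitive, $l=1$, and then $l'=0$.

**The families.** We use two results about complex surfaces.

- Since $\kappa$ is orthogonal to no $(-2)$-class, the Torelli and surjectivity theorems give a family of marked K3 surfaces with Kähler class $\kappa$ over $\{[\Omega]:\Omega^2=0,\ \Omega\cdot\bar\Omega>0,\ \Omega\cdot\kappa=0\}$; see [BHPV, Ch. VIII] and [Sm]. Let $\mathcal D$ be the component containing the given surface. By Moser's theorem, all fibres over $\mathcal D$ are symplectomorphic to $(M,\omega)$, compatibly with the markings.
- On a compact Kähler surface, a real $(1,1)$-class in the forward cone that is positive on every curve is Kähler (Buchdahl [Bu], Lamari [La]).

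The use of complex structures with few curves to construct balls in K3 surfaces follows Entov–Verbitsky [EV].

Fix $A\in S$. The integral classes in the real span of $\kappa$ and $A$ are the multiples of $A$. Otherwise $\kappa$ would lie in a rational plane and would vanish on a nonzero integral class. So a very general point of $\mathcal D\cap A^\perp$ gives a surface $M_0$ with Picard group $\mathbb ZA$. By Riemann–Roch and adjunction, $M_0$ has exactly one irreducible curve. It is a smooth sphere $\Gamma_0$ in class $A$.

Let $M_s$ be the family over a small holomorphic disc in $\mathcal D$ transverse to $A^\perp$. Choose points $p(s,w)\in M_s$, holomorphic in $(s,w)$, such that $w\mapsto p(0,w)$ crosses $\Gamma_0$ transversally at $w=0$. By Remark 3.2, this gives data over a small 4-disc.

We claim that, on a small enough disc, the only irreducible curve of nonpositive $a$-area is the proper transform of $\Gamma_0$ over the origin. Suppose $\Gamma\subset M_s$ has multiplicity $m$ at $p(s,w)$ and $\kappa\cdot\Gamma\le m\delta$. Adjunction and the Hodge index theorem give
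$$m(m-1)\le\Gamma^2+2\le m^2\delta^2/\kappa^2+2.$$
Since $\delta^2<\kappa^2$, this bounds $m$, and hence $\kappa\cdot\Gamma$.

The intersection form is negative definite on $\langle\kappa,\operatorname{Re}\Omega_s,\operatorname{Im}\Omega_s\rangle^\perp$, uniformly in $s$. As $\Gamma^2\ge-2$ and $\Gamma\cdot\Omega_s=0$, only finitely many classes can occur. After shrinking the disc, those that occur are of type $(1,1)$ on $M_0$, and so are multiples of $A$. This forces $s=0$, $\Gamma=\Gamma_0$ and $w=0$, proving the claim.

By Buchdahl–Lamari, the data away from the origin are good. By Proposition 3.1, $\delta$ is admissible and the disc defines a class $z_A\in H_4(\mathrm{Fr},\mathrm{Emb}_\delta)$. The claim gives $\ell_{A'-E}(z_A)=0$ for all other $A'\in S$.

The sphere over the origin is cut out transversally. Indeed, let $N=\mathcal O(-2)$ be the normal bundle of $\Gamma_0$, and let $p=p(0,0)$. The obstruction space is the middle term of
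$$0\to N_p\to H^1(N(-p))\to H^1(N)\to0.$$
The direction $\partial_w$ spans $N_p$. The direction $\partial_s$ has nonzero image in $H^1(N)\cong\mathbb C$, because $A$ does not remain of type $(1,1)$ to first order. Hence $\ell_{A-E}(z_A)=\pm1$.

The classes $z_A$, $A\in S$, are therefore linearly independent. Since $\mathrm{Fr}$ has finite-dimensional homology, $H_3(\mathrm{Emb}_\delta;\mathbb Q)$ is infinite-dimensional. Finally, $\mathrm{Emb}_\delta$ is a $U(2)$-bundle over $\mathcal I_\delta$, so $\mathcal I_\delta$ is not weakly equivalent to a finite complex. ∎
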